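\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\oH}{\overline{H}}
\newcommand{\of}{\bar{f}}
\newcommand{\me}{\mathcal{E}}

\begin{document}

\title{KPZ exponents for 1D nonlinear growth at fixed noise strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a one-dimensional interface driven by diffusion, by a strictly convex Lipschitz function of its slope, and by a spatially smooth random forcing that is white in time or applied at integer times. The strength of the forcing is arbitrary and stays fixed. We prove that if the interface starts from a line of almost any slope, then its height at time $t$ has variance $t^{2/3+o(1)}$, its characteristics wander a distance $t^{2/3+o(1)}$, and its increments below this distance have the size of Brownian increments. The lower bounds hold for every slope. This establishes the KPZ exponents for a class of growth equations with no known linearizing transform and no explicit invariant measure. The class includes the nonlinearity $\sqrt{1+(\partial_xf)^2}$ of Kardar, Parisi and Zhang.
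\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $f(x,t)$ be the height, at location $x\in\R$ and time $t\ge0$, of an interface that grows according to
\begin{equation}\label{eq:model}
df=\Bigl(\frac12\partial_x^2f+H(\partial_xf)\Bigr)dt+dY,
\end{equation}
where $Y$ is a random forcing. We make two assumptions on the nonlinearity $H:\R\to\R$.
\begin{itemize}
\item {\it Regularity.} $H$ is smooth, and its derivatives of every order $k\ge1$ are bounded.
\item {\it Strict convexity.} $H''>0$ everywhere, and $u^{-2}\log H''(u)\to0$ as $|u|\to\infty$.
\end{itemize}
Two examples, for any $\lambda>0$, are $H(u)=\lambda\log\cosh u$ and
\begin{equation}\label{eq:kpzH}
H(u)=\lambda\sqrt{1+u^2}.
\end{equation}
The second describes growth along the normal direction. The KPZ equation was obtained from it in \cite{kpz} by expanding the square root.

Next, take a nonzero $\varphi\in C_c^\infty(\R)$ such that $R(x):=\int\varphi(z)\varphi(z+x)dz$ is nonincreasing on $[0,\infty)$. For instance, any even, nonnegative, unimodal $\varphi$ will do. Fix $r_0>0$ with $R(r_0)=0$. The forcing is of one of the following two types.
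\begin{itemize}
\item {\it White in time.} $Y(x,t)=\int_0^t\int\varphi(x-z)W(ds,dz)$, where $W$ is space-time white noise.
\item {\it Kicked.} $Y(x,t)=\sum_{1\le s\le t}\sigma(\zeta_s(x))$, where $\zeta_s=\varphi*W_s$ and $W_1,W_2,\ldots$ are independent white noises on $\R$. Here $\sigma$ is smooth, its derivatives of every order $k\ge1$ are bounded, and $\inf\sigma'>0$.
\end{itemize}
In the kicked case the noise need not be Gaussian, and \eqref{eq:model} is a recursion in discrete time: $f(\cdot,t)=\Psi(f(\cdot,t-1))+\sigma(\zeta_t)$, where $\Psi$ is the time-one map of the unforced equation.

Let $f_\rho$ be the solution with $f_\rho(x,0)=\rho x$. We will show that the growth rate
\begin{equation}\label{eq:rate}
\oH(\rho):=\lim_{t\to\infty}\frac{\E f_\rho(0,t)}{t}
\end{equation}
exists and is a finite convex function of $\rho$. Call a slope $\rho$ \emph{regular} if
\[
\limsup_{\eta\to0}\frac{\oH(\rho+\eta)+\oH(\rho-\eta)-2\oH(\rho)}{\eta^2}<\infty.
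\]
Since $\oH$ is convex, Lebesgue almost every slope is regular.

The characteristic of a solution $f$ through $(x,t)$ is the backward diffusion
\begin{equation}\label{eq:polymer}
\gamma_s=x+\int_s^tH'(\partial_xf(\gamma_u,u))\,du+B_{t-s},\qquad 0\le s\le t,
\end{equation}
where $B$ is an independent Brownian motion. Following \cite{bk}, we call it the \emph{generalized polymer}. We write $\langle\cdot\rangle$ for the average over $B$ with the forcing held fixed. For the polymer of $f_\rho$ from $(0,t)$, let
\[
v_t(\rho):=\E\langle\gamma_0\rangle,\qquad \xi_t(\rho):=\E\langle|\gamma_0-v_t(\rho)|\rangle.
\]

\begin{thm}\label{thm:main}
Let $H$ and $Y$ be as above. There is a positive sequence $\epsilon_t=t^{-o(1)}$ with the following property. For each $\rho\in\R$ there are constants $c,C>0$ such that, for all large integers $t$,
\begin{equation}\label{eq:mainlow}
\Var f_\rho(0,t)\ge c\,\epsilon_tt^{2/3},\qquad \xi_t(\rho)\ge c\,\epsilon_tt^{2/3},
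\end{equation}
and
\begin{equation}\label{eq:mainrough}
cx\le\Var\bigl(f_\rho(x,t)-f_\rho(0,t)\bigr)\le Cx\qquad\text{for } r_0\le x\le\epsilon_tt^{2/3}.
\end{equation}
If $\rho$ is regular, then in addition
\begin{equation}\label{eq:mainup}
\Var f_\rho(0,t)\le Ct^{2/3},\qquad \xi_t(\rho)\le Ct^{2/3},\qquad 0\le t\oH(\rho)-\E f_\rho(0,t)\le Ct^{1/3}.
\end{equation}
Thus, for almost every $\rho$, the fluctuation, wandering and roughness exponents are $1/3$, $2/3$ and $1/2$.
\end{thm}

\begin{remark}
The sequence $\epsilon_t$ is given in \eqref{eq:params}. For the nonlinearity \eqref{eq:kpzH} it is of order $(\log t)^{-6}$. Any other positive viscosity reduces to \eqref{eq:model} by rescaling space, and concave nonlinearities are covered by changing the sign of $f$.
\end{remark}

\begin{remark}\label{rem:avg}
Averaging over the slope removes the exceptional set. For every bounded interval $I$, we have $\int_I\Var f_\rho(0,t)\,d\rho=O(t^{2/3})$.
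\end{remark}

\begin{remark}
We expect every slope to be regular, but we do not prove it. For a prescribed slope such as $\rho=0$, the bounds \eqref{eq:mainlow} and \eqref{eq:mainrough} are unconditional, while \eqref{eq:mainup} requires regularity. We do not identify the limit law. The proof uses invariance under continuous translations of space, so it does not cover lattice models.
\end{remark}

\subsection{Background}
Kardar, Parisi and Zhang \cite{kpz} predicted the above exponents for one-dimensional interfaces whose growth rate depends nonlinearly on the slope, whatever the details of the rule. For general rules, what has been proved is mainly \emph{weak} universality. Adhikari and Chatterjee \cite{ac} showed that a lattice surface with a smooth, symmetric, shift-equivariant rule and noise of size $N^{-1/4}$ converges, over $N$ steps, to the KPZ equation; see \cite{llwz} for later work on this model. Hairer and Quastel \cite{hq} and Hairer and Xu \cite{hx} obtained the same limit for equations of the form \eqref{eq:model} with vanishing noise or nonlinearity, and Yang \cite{yang} treats a related class in infinite volume. In these results the small parameter is tied to the time horizon, and the system is observed only until the nonlinearity first becomes relevant. The discussion in \cite{ac} separates them from \emph{strong} universality, where the noise is fixed and $t\to\infty$. Theorem \ref{thm:main} proves the exponents predicted by strong universality.

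At fixed noise strength, the exponents are known for exactly solvable models, among them the KPZ equation itself \cite{bqs,wu}, and for certain models with explicit product invariant measures \cite{bs,lns}. Much less is available without such structure. Chatterjee \cite{ch23} bounded the variance by $O(t/\log t)$ for a class of lattice growth rules, and Gu and Komorowski \cite{gk} proved superconcentration for the KPZ equation with smooth noise. For polymers in certain Gaussian environments, the wandering exponent has been bounded below by $3/5$ and above by $3/4$ \cite{btv,mej}. Equation \eqref{eq:model} with a general convex $H$ is the setting of Bakhtin and Khanin \cite{bk}. They conjecture that increments are Brownian at large scales, and derive the exponents heuristically from their conjectures and the quadratic behavior of the shape function. We are not aware of an earlier proof of any of the three exponents in that setting.

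Our starting point is an integration by parts formula of Gu and Quastel \cite{gq}. They proved it for quadratic $H$ by means of the Feynman--Kac formula, observed that two polymers contribute nothing to it after they first meet, and used it to show that the stochastic Burgers equation preserves white noise. Related identities between covariances and coalescence in solvable models appear in \cite{gqx,rszz}. We show that the formula is a consequence of translation invariance alone, so that it holds for every $H$. When $H$ is Lipschitz, the kernel in the formula obeys deterministic bounds. These bounds take the place of an explicit invariant measure.

Three other ingredients have precedents. Bounding the variance by the displacement of a characteristic, and the displacement by a change of slope, is the scheme of \cite{cg,bcs,bqs}; see \cite{np,ch13} for the role of curvature. Lemma \ref{lem:shear} is a finite-time, viscous version of the shear argument of Bakhtin and Dow \cite{bd}. Theorem \ref{thm:sandwich} adapts the local comparison method of Cator and Pimentel \cite{cp}. As there is no sum or maximum over paths in our setting, we replace path-crossing arguments by a supersolution (Lemma \ref{lem:softmax}).

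\subsection{Outline of the paper}
Sections \ref{sec:conv} and \ref{sec:polymer} set up notation and comparison principles. Section \ref{sec:incr} states the basic bounds on spatial increments, and Section \ref{sec:ibp} proves them. Section \ref{sec:further} draws two consequences of strict convexity. The upper bounds are proved in Section \ref{sec:upper}. Section \ref{sec:lower} compares $f_\rho$ locally with solutions started from rough data, and Section \ref{sec:final} deduces the lower bounds.

\section{Conventions}\label{sec:conv}
Let $b_*:=\sup|H'|$. Unless we say otherwise, $c$ and $C$ denote positive constants that depend only on $H$, $\varphi$, $r_0$ and $\sigma$, and $A\lesssim B$ is short for $A\le CB$. ``For large $t$'' means for all integers $t$ beyond a threshold, which may also depend on a bounded interval containing the slopes under discussion.

To treat both types of forcing together, let $m$ be Lebesgue measure on $(0,\infty)$ in the white case and counting measure on the positive integers in the kicked case. Then $m((s,s+1])=1$ for all $s\ge0$. Let $a_s(x):=1$ in the white case and $a_s(x):=\sigma'(\zeta_s(x))$ in the kicked case, so that $c\le a_s\le C$.

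Call $g:\R\to\R$ \emph{admissible} if it is locally Lipschitz and its derivative grows at most polynomially. Almost surely, $Y$ and its spatial derivatives grow at most polynomially in $x$, locally uniformly in $t$. The function $f-Y$ solves a parabolic equation with a globally Lipschitz nonlinearity. Picard iteration in polynomially weighted spaces therefore gives, for all admissible $g$ at once, a unique solution of \eqref{eq:model} that starts from $g$ and stays admissible, locally uniformly in time. It is smooth in $x$ for $t>0$. We denote its value at time $t$ by $\Phi_tg$.

We will need an auxiliary initial condition that resembles Brownian motion below a large scale $L\ge0$. Let $W_0$ be a white noise on $\R$ independent of the forcing, and put
\[
\varphi_L(x):=\int_0^L\varphi(x-y)dy,\qquad \omega_L:=\varphi_L*W_0.
\]
Thus $\omega_0=0$. The covariance function of $\omega_L$ is $R_L(x)=\int(L-|y|)_+R(x-y)dy$, and so $-R_L'(x)=\int_0^L(R(x-y)-R(x+y))dy$. Since $R$ is even and nonincreasing on $[0,\infty)$, this gives
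\begin{equation}\label{eq:RL}
0\le-R_L'(x)\le\int R\quad(x\ge0),\qquad -R_L'(x)=\int_{-x}^xR\quad(0\le x\le L-r_0).
\end{equation}
If $g(x)=\rho x+\omega_L(x)$, then $\Phi_tg(x)-\rho x$ is stationary in $x$. By Duhamel's formula and Gronwall's inequality, $\partial_x\Phi_tg$ has moments of all orders, bounded locally uniformly in $t$.

\begin{lmm}\label{lem:max}
Let $U$ be a continuous process on $\R$ with $U(0)=0$ and $\E|U(y)-U(y')|^4\lesssim|y-y'|^2$. Then for all $r>0$,
\[
\E\sup_y\bigl(|U(y)|-r|y|\bigr)\lesssim r^{-1}.
\]
\end{lmm}
\begin{proof}
Let $U_k$ be the maximum of $|U(y)|$ over $|y|\le2^kr^{-2}$. Kolmogorov's criterion and scaling give $\E U_k^4\lesssim4^kr^{-4}$. The supremum is at most $U_0+\sum_{k\ge0}(U_{k+1}-2^k/r)_+$. Now use $(u-a)_+\le u^4/a^3$.
\end{proof}

\section{The generalized polymer}\label{sec:polymer}
Consider the diffusion \eqref{eq:polymer} with $H'(\partial_xf)$ replaced by a drift $b$ such that $|b|\le b_*$. Whatever the drift is,
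\begin{equation}\label{eq:speed}
|\gamma_s-x|\le b_*(t-s)+|B_{t-s}|.
\end{equation}
If $w$ and $e$ have polynomial growth and $\partial_sw=\frac12\partial_x^2w+b\,\partial_xw+e$, then It\^o's formula gives
\begin{equation}\label{eq:fk}
w(x,t)=\Bigl\langle w(\gamma_0,0)+\int_0^te(\gamma_s,s)ds\Bigr\rangle.
\end{equation}
If $w$ also jumps at integer times, the jumps along $\gamma$ are added to the right side. The difference of two solutions $f,\tilde f$ of \eqref{eq:model} satisfies this linear equation with $e=0$ and the \emph{secant drift}
\[
b=\int_0^1H'\bigl(\theta\partial_xf+(1-\theta)\partial_x\tilde f\bigr)d\theta.
\]

\begin{lmm}\label{lem:comp}
Let $g$ and $h$ be admissible.
\begin{enumerate}
\item[(i)] $\Phi_t$ commutes with the addition of constants, and $g\le h$ implies $\Phi_tg\le\Phi_th$.
\item[(ii)] If $h-g$ is nondecreasing, then so is $\Phi_th-\Phi_tg$.
\item[(iii)] If $\gamma$ is the polymer from $(x,t)$ of the solution started at $g$, then
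\[
\Phi_th(x)\ge\Phi_tg(x)+\langle(h-g)(\gamma_0)\rangle.
\]
\end{enumerate}
\end{lmm}
\begin{proof}
For (i) and (ii), apply \eqref{eq:fk} with the secant drift. In (ii), use also that two solutions of a one-dimensional stochastic differential equation driven by the same Brownian motion keep their order. For (iii), apply \eqref{eq:fk} with the drift $H'(\partial_x\Phi_sg)$, for which $e\ge0$ by convexity.
\end{proof}

\begin{lmm}\label{lem:super}
There are deterministic functions $\pi_\tau\ge0$, $\tau>0$, with $\int\pi_\tau\lesssim1+\tau$ and the following property. Suppose that $S$ and $e$ have polynomial growth, that $S$ satisfies \eqref{eq:model} with the term $e\,dt$ added on the right, and that $S(\cdot,0)\ge g$. Then, with $e_-=\max\{-e,0\}$,
\[
\Phi_tg(x)\le S(x,t)+\int_0^t\int\pi_{t-s}(y-x)e_-(y,s)\,dy\,ds.
\]
\end{lmm}
\begin{proof}
By \eqref{eq:fk} with the secant drift, it suffices to bound the density of $\gamma_{t-\tau}-x$ by $\pi_\tau$, uniformly over drifts. For $\tau\le1$, Aronson's bound \cite{aronson} allows $\pi_\tau(y)=C\tau^{-1/2}e^{-cy^2/\tau}$. For $\tau>1$, apply that bound on the last unit of time and use \eqref{eq:speed}. This allows
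\[
\pi_\tau(y)=C\bigl\langle\exp\bigl(-c(|y|-b_*\tau-|B_{\tau-1}|)_+^2\bigr)\bigr\rangle.\qedhere
\]
\end{proof}

Define $\Lambda_t(\rho):=\E f_\rho(0,t)$ and $V_t(\rho):=\Var f_\rho(0,t)$, and let
\begin{align*}
Q_t(\rho,\eta)&:=\Lambda_t(\rho+\eta)+\Lambda_t(\rho-\eta)-2\Lambda_t(\rho),\\
\kappa_t(\rho,\eta)&:=v_t(\rho+\eta)-v_t(\rho-\eta).
\end{align*}
By Lemma \ref{lem:comp}(iii), $\Lambda_t(\rho')\ge\Lambda_t(\rho)+(\rho'-\rho)v_t(\rho)$. So $\Lambda_t$ is convex, and $v_t$ is a nondecreasing choice of subgradient, with $|v_t|\le b_*t$. It follows that $Q_t(\rho,\cdot)$ is convex and nondecreasing on $[0,\infty)$, and that for $\eta>0$,
\begin{equation}\label{eq:Qkappa}
Q_t(\rho,\eta)\le\eta\,\kappa_t(\rho,\eta)\le Q_t(\rho,2\eta),\qquad \kappa_t(\rho,\eta)\le2b_*t.
\end{equation}
Also, \eqref{eq:speed} gives $\xi_t(\rho)\lesssim t$ for $t\ge1$.

\section{Bounds on spatial increments}\label{sec:incr}
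The following theorem is the probabilistic input to the rest of the paper. Its proof does not use the convexity of $H$.

\begin{thm}\label{thm:incr}
Take $\rho\in\R$, $L\ge0$ and a real number $t>0$. Let $f$ be the solution started from $\rho x+\omega_L(x)$, and let $\of(x):=f(x,t)-\E f(x,t)$. The following hold, with constants that do not depend on $\rho$, $L$ or $t$.
\begin{enumerate}
\item[(i)] $\E(\of(x)-\of(0))^{2n}\le(2n-1)!!\,(C|x|)^n$ for all $x\in\R$ and $n\ge1$.
\item[(ii)] $V_t(\rho)\lesssim1+\xi_t(\rho)$.
\item[(iii)] There is $L(t)$ such that if $L=L(t)$, then $\E(\of(x)-\of(0))^2\ge cx$ for $r_0\le x\le t$.
\end{enumerate}
\end{thm}

We postpone the proof to the next section and first record a consequence.

\begin{cor}\label{cor:grad}
For all $\rho,x\in\R$, $s\ge0$ and $p\ge2$, we have $\|\partial_xf_\rho(x,s)-\rho\|_{L^p}\lesssim\sqrt p$.
\end{cor}
\begin{proof}
Write $u=\partial_xf_\rho$, and let $N<\infty$ be the supremum of $\|u(0,s)-\rho\|_{L^p}$ over a bounded interval of times that starts at $0$. Let $P$ be the heat semigroup. Take $\delta\in(0,1)$ and $s_0=(s-\delta)_+$. By Duhamel's formula,
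\begin{align*}
u(\cdot,s)-\rho={}&\partial_xP_{s-s_0}\bigl(f_\rho(\cdot,s_0)-\rho\,\cdot\bigr)+\int_{s_0}^s\partial_xP_{s-\tau}\bigl(H(u(\cdot,\tau))-H(\rho)\bigr)d\tau\\
&+\int_{(s_0,s]}P_{s-\tau}\partial_xY(\cdot,d\tau).
\end{align*}
The first term vanishes if $s_0=0$. Otherwise its $L^p$ norm is at most $C\sqrt p\,\delta^{-1/4}$, by Theorem \ref{thm:incr}(i). The second term has norm at most $C\sqrt\delta\,N$. The third has norm at most $C\sqrt p$: it is a Gaussian variable of bounded variance in the white case, and it comes from at most one kick in the kicked case. Choosing $\delta$ small gives $N\lesssim\sqrt p$.
\end{proof}

\section{Proof of Theorem \ref{thm:incr}}\label{sec:ibp}
Let $\gamma^{x'}$ and $\gamma^x$ be polymers of $f$ from $(x',t)$ and $(x,t)$, driven by independent Brownian motions. Define
\begin{equation}\label{eq:K}
K(x',x):=-\Bigl\langle R_L'(\gamma^x_0-\gamma^{x'}_0)+\int_{(0,t]}a_s(\gamma^x_s)a_s(\gamma^{x'}_s)R'(\gamma^x_s-\gamma^{x'}_s)\,m(ds)\Bigr\rangle.
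\end{equation}
The expression inside the brackets changes sign when the two paths are exchanged. In particular, $K(x,x)=0$.

\begin{lmm}\label{lem:ibp}
Let $\chi$ be a polynomial in $k$ variables and $F=\chi(\of(x_1),\ldots,\of(x_k))$. Then
\[
\E[\of'(x)F]=-\sum_{i=1}^k\E\bigl[\partial_i\chi(\of(x_1),\ldots,\of(x_k))\,K(x_i,x)\bigr].
\]
\end{lmm}
\begin{proof}
The white noises up to time $t$, including $W_0$, form an isonormal Gaussian process over the space $\mathfrak H$ of functions of $(s,z)\in[0,t]\times\R$ that are square integrable for $(\delta_0+m)(ds)\,dz$.

Shift this process by $\varepsilon h$, where $h\in\mathfrak H$. The change in the initial data is $\varepsilon\varphi_L*h(0,\cdot)$. The change in the forcing at time $s$ is $\varepsilon a_s\,(\varphi*h(s,\cdot))\,m(ds)$ to first order. By \eqref{eq:fk} with the secant drift, $f(x,t)$ changes by at most a constant times $|\varepsilon|\|h\|_{\mathfrak H}$, where the constant depends on $t$ and $L$. As $\varepsilon\to0$, the secant drift converges locally uniformly to $H'(\partial_xf)$, so the same formula identifies the directional derivative. A function that is Lipschitz along $\mathfrak H$ has all moments and is Malliavin differentiable, and its Malliavin derivative is given by its directional derivatives \cite[Sections 4.5 and 5.11]{bog}. Hence
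\begin{equation}\label{eq:D}
D_{0,z}\of(x)=\langle\varphi_L(\gamma^x_0-z)\rangle,\qquad D_{s,z}\of(x)=\langle a_s(\gamma^x_s)\varphi(\gamma^x_s-z)\rangle\quad(s>0).
\end{equation}
In particular, $\partial_zD\of(x)$ is a bounded $\mathfrak H$-valued random variable.

Now write the chaos expansions $\of(x)=\sum_nI_n(k_n^x)$ and $F=\sum_nI_n(l_n)$, with symmetric kernels (see \cite[Chapter 1]{nualart}). By translation invariance, $k_n^x$ is obtained from $k_n^0$ by replacing each spatial variable $z_j$ with $z_j-x$. We have
\begin{equation}\label{eq:chaos}
\E[\of(x)F]=\sum_nn!\,(k_n^x,l_n).
\end{equation}
By symmetry, the $x$-derivative of the $n$th term is $-n\cdot n!\,(\partial_{z_1}k_n^x,l_n)$. Moreover,
\[
\sum_nn\cdot n!\,\|\partial_{z_1}k_n^x\|^2=\E\|\partial_zD\of(x)\|_{\mathfrak H}^2<\infty,\qquad \sum_nn\cdot n!\,\|l_n\|^2=\E\|DF\|_{\mathfrak H}^2<\infty.
\]
So the differentiated series converges uniformly in $x$, and
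\[
\E[\of'(x)F]=\frac{d}{dx}\E[\of(x)F]=-\E\bigl(\partial_zD\of(x),DF\bigr)_{\mathfrak H}.
\]
To finish, apply the chain rule to $DF$ and insert \eqref{eq:D}. Then use the identity
\[
\int\varphi'(y-z)\varphi(y'-z)dz=R'(y-y')
\]
and its analogue for $\varphi_L$.
\end{proof}

The next lemma holds for every realization of the noise. Fix $z_0\in(0,r_0)$ with $R'(z_0)<0$, and let $r_1:=r_0+2b_*$.

\begin{lmm}\label{lem:K}
For $x>0$, we have $0\le K(0,x)\le C$. If $L=0$, then
\[
K(0,x)\lesssim\langle1\{\gamma_0^x-\gamma_0^0\le r_1\}\rangle.
\]
If $L$ is large enough, depending only on $t$, then $K(0,x)\ge c$ for $z_0\le x\le t$.
\end{lmm}
\begin{proof}
All probabilities in this proof refer to the two Brownian motions. Consider the gap $d_\tau:=\gamma^x_{t-\tau}-\gamma^0_{t-\tau}$, $0\le\tau\le t$, and let $T$ be its first zero. After time $T$ the two paths are exchangeable, by the strong Markov property. So the part of \eqref{eq:K} that comes after $T$ averages to zero. Before $T$ the gap is positive, and therefore $-R'(d_\tau)$ and $-R_L'(d_\tau)$ are nonnegative. This proves that $K(0,x)\ge0$.

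The gap is $\sqrt2$ times a Brownian motion, plus a drift bounded by $2b_*$. Let $J\subset(0,r_0)$ be a compact neighborhood of $z_0$ on which $-R'\ge c$. By Girsanov's theorem, the following hold at any stopping time, uniformly over the drift.
\begin{enumerate}
\item[(a)] If the gap is in $(0,r_0]$ and at least one unit of time remains, then it hits zero within that unit with conditional probability at least $c$.
\item[(b)] If the gap equals $z_0$, then with conditional probability at least $c$ it stays in $J$ for one unit of time, or until time $t$ if that comes first.
\end{enumerate}

Let $\tau_1$ be the first time the gap is at most $r_0$, and let $\tau_{k+1}$ be the first such time that is at least $\tau_k+1$. Outside the intervals $[\tau_k,\tau_k+1)$, the integrand in \eqref{eq:K} vanishes. Each of these intervals contributes at most $C$. By (a), the probability that $\tau_k\le t$ and $\tau_k<T$ is at most $(1-c)^{k-1}\langle1\{\tau_1\le t\}\rangle$. Thus the integral term contributes at most $C\langle1\{\tau_1\le t\}\rangle$. The other term is bounded by \eqref{eq:RL}, and it is absent when $L=0$. This proves that $K(0,x)\le C$.

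To get the bound for $L=0$, we check that given $\tau_1\le t$, the event $d_t\le r_1$ has probability at least $c$. If $\tau_1\le t-1$, then the paths meet with probability at least $c$, and after that $d_t\le0$ with probability at least $1/2$. If $\tau_1>t-1$, then $d_t\le r_1$ whenever the remaining Brownian increment is nonpositive.

Finally, let $z_0\le x\le t$, and take $L\ge2r_0$ so large that $d_t\le L-r_0$ with probability at least $1/2$. This is possible by \eqref{eq:speed}. Suppose the gap hits $z_0$. Then by (b), with conditional probability at least $c$, it stays in $J$ either during an interval of $m$-measure one or until time $t$. In the first case the integral in \eqref{eq:K} contributes at least $c$. In the second case the term $-R_L'(d_t)$ does, by \eqref{eq:RL}. If the gap never hits $z_0$ and $d_t\le L-r_0$, then again $-R_L'(d_t)\ge c$. All other contributions before $T$ are nonnegative, so $K(0,x)\ge c$.
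\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:incr}]
Let $x>0$ and $U_x:=\of(x)-\of(0)$. By Lemma \ref{lem:ibp} and $K(x,x)=0$,
\[
\frac{d}{dx}\E U_x^{2n}=2n\,\E[\of'(x)U_x^{2n-1}]=2n(2n-1)\,\E[U_x^{2n-2}K(0,x)].
\]
Since $K(0,x)\le C$, part (i) follows by induction on $n$, and by stationarity for $x<0$. Taking $n=1$ and using the lower bound in Lemma \ref{lem:K} gives $\E U_x^2\ge c(x-z_0)$ for $z_0\le x\le t$. As $z_0<r_0$, this proves (iii).

For (ii), take $L=0$. The derivative of $\Cov(\of(x),\of(0))$ is $-\E K(0,x)$. This covariance tends to zero as $x\to\infty$, by \eqref{eq:chaos} and dominated convergence. Therefore
\[
V_t(\rho)=\int_0^\infty\E K(0,x)dx\lesssim\int_0^\infty\E\langle1\{\gamma_0^x-\gamma_0^0\le r_1\}\rangle dx.
\]
Write $v=v_t(\rho)$. If $\gamma_0^x-\gamma_0^0\le r_1$, then one of $|\gamma_0^0-v|$ and $|\gamma_0^x-x-v|$ is at least $(x-r_1)/2$. Under $\E\langle\cdot\rangle$ these two variables have the same law, with mean $\xi_t(\rho)$. So the last integral is at most $r_1+4\xi_t(\rho)$.
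\end{proof}

\section{Further estimates from strict convexity}\label{sec:further}
From now on $t$ is a large integer. The variables $\partial_xf_\rho(x,s)-\rho$ and $\omega_L'(x)$ have Gaussian tails, uniformly in $\rho$, $x$, $s$ and $L$. For the first this is Corollary \ref{cor:grad}. The second is a centered Gaussian with variance at most $4\|\varphi\|_{L^2}^2$. So we can fix a constant $C_0$ such that $M:=C_0\sqrt{\log t}$ satisfies, for large $t$,
\begin{equation}\label{eq:M}
\E\bigl[(M+U)^21\{U>M/2\}\bigr]\le t^{-4}
\end{equation}
whenever $U$ is the maximum of the absolute values of at most two such variables. Let
\[
\beta:=\min\Bigl\{1,\ \min_{|u|\le2M}H''(u)\Bigr\}.
\]
Our convexity assumption gives $\beta=t^{-o(1)}$. For $p,p'\in[-2M,2M]$ and $\theta\in[0,1]$,
\begin{equation}\label{eq:jensen}
\theta H(p)+(1-\theta)H(p')-H(\theta p+(1-\theta)p')\ge\frac\beta2\theta(1-\theta)(p-p')^2.
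\end{equation}

The first lemma says that $\Phi_t$ nearly commutes with taking maxima.

\begin{lmm}\label{lem:softmax}
For large $t$, there are random variables $\me(x)\ge0$ with $\E\me(x)\le t^{-1}$ such that the following hold simultaneously for all $M$-Lipschitz functions $g,g_1,g_2$ with $g\le\max\{g_1,g_2\}$.
\begin{enumerate}
\item[(i)] $\Phi_tg(x)\le\beta^{-1}\log\bigl(e^{\beta\Phi_tg_1(x)}+e^{\beta\Phi_tg_2(x)}\bigr)+\me(x)$.
\item[(ii)] If $\me(x)\le t^{-1/2}$ and $\Phi_tg_2(x)\le\Phi_tg(x)-t^{1/4}$, then $\Phi_tg(x)\le\Phi_tg_1(x)+2t^{-1/2}$.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $h_i(\cdot,s):=\Phi_sg_i$ and $S:=\beta^{-1}\log(e^{\beta h_1}+e^{\beta h_2})$. Write $p=\partial_xh_1$, $p'=\partial_xh_2$ and $\theta=e^{\beta(h_1-S)}$. Then $\partial_xS=\theta p+(1-\theta)p'$ and
\[
\partial_x^2S=\theta\partial_x^2h_1+(1-\theta)\partial_x^2h_2+\beta\theta(1-\theta)(p-p')^2.
\]
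Also, $S-Y$ is the same function of $h_1-Y$ and $h_2-Y$ as $S$ is of $h_1$ and $h_2$. Differentiating it in time, we find that $S$ satisfies \eqref{eq:model} with the extra term $e\,dt$, where
\[
e=\theta H(p)+(1-\theta)H(p')-H(\theta p+(1-\theta)p')-\frac\beta2\theta(1-\theta)(p-p')^2.
\]
Let $U:=\max\{|\partial_xf_M-M|,|\partial_xf_{-M}+M|\}$. By Lemma \ref{lem:comp}(ii), both $p$ and $p'$ lie between $\partial_xf_{-M}$ and $\partial_xf_M$, so $|p|,|p'|\le M+U$. Where $U\le M$, we have $e\ge0$ by \eqref{eq:jensen}. Elsewhere $e\ge-(M+U)^2$. Since $S(\cdot,0)\ge g$, Lemma \ref{lem:super} gives (i) with
\[
\me(x):=\int_0^t\int\pi_{t-s}(y-x)\bigl((M+U)^21\{U>M\}\bigr)(y,s)\,dy\,ds.
\]
This does not depend on $g,g_1,g_2$, and $\E\me(x)\lesssim t^{-2}$ by \eqref{eq:M}.

Under the hypotheses of (ii), part (i) gives
\[
e^{\beta\Phi_tg_1(x)}\ge e^{\beta(\Phi_tg(x)-t^{-1/2})}\bigl(1-e^{-\beta(t^{1/4}-1)}\bigr).
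\]
Take logarithms and use $\beta=t^{-o(1)}$.
\end{proof}

The second lemma bounds the curvature of $\Lambda_t$ from below.

\begin{lmm}\label{lem:shear}
For large $t$ and all $\eta\in(0,1]$, we have $Q_t(\rho,\eta)\ge\beta\eta^2t-2/t$.
\end{lmm}
\begin{proof}
Let $\varepsilon:=\beta\eta$. Let $h_\pm$ solve \eqref{eq:model}, with the same forcing, but with nonlinearity $H(u)\mp\varepsilon u$ and initial data $(\rho\pm\eta)x$. The law of the noise is unchanged if its slice at time $s$ is translated by $\pm\varepsilon s$ for every $s$. Hence $h_\pm$ has the same law as the field $(x,s)\mapsto f_{\rho\pm\eta}(x\mp\varepsilon s,s)$. In particular,
\begin{equation}\label{eq:shearmean}
\E h_\pm(0,t)=\Lambda_t(\rho\pm\eta)\mp\varepsilon(\rho\pm\eta)t,
\end{equation}
and \eqref{eq:M} applies to $U:=\max_\pm|\partial_xh_\pm-(\rho\pm\eta)|$.

Let $S:=\frac12(h_++h_-)+\varepsilon^2s/(2\beta)$, so that $S(x,0)=\rho x$. With $p_\pm=\partial_xh_\pm$, the function $S$ satisfies \eqref{eq:model} with the extra term $e\,dt$, where
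\[
e=\frac{H(p_+)+H(p_-)}2-H\Bigl(\frac{p_++p_-}2\Bigr)-\frac\varepsilon2(p_+-p_-)+\frac{\varepsilon^2}{2\beta}.
\]
For large $t$ we have $|p_\pm|\le M+U$. Where $U\le M$, \eqref{eq:jensen} gives
\[
e\ge\frac\beta8\Bigl(p_+-p_--\frac{2\varepsilon}\beta\Bigr)^2\ge0.
\]
Elsewhere $e\ge-(M+U)$. So by Lemma \ref{lem:super} and \eqref{eq:M}, $\Lambda_t(\rho)\le\E S(0,t)+1/t$. By \eqref{eq:shearmean}, this reads
\[
\tfrac12Q_t(\rho,\eta)\ge\varepsilon\eta t-\frac{\varepsilon^2t}{2\beta}-\frac1t=\tfrac12\beta\eta^2t-\frac1t.\qedhere
\]
\end{proof}

\section{The upper bound}\label{sec:upper}
We first control the polymer and the growth of the mean by the curvature of $\Lambda_t$. This step applies to every slope.

\begin{lmm}\label{lem:local}
For large $t$ and all $\eta\in(0,\beta]$,
\begin{align}
\xi_t(\rho)&\lesssim\eta^{-2}+\kappa_t(\rho,\eta),\label{eq:local}\\
\Lambda_{2t}(\rho)-2\Lambda_t(\rho)&\lesssim\eta^{-1}+Q_t(\rho,4\eta).\label{eq:double}
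\end{align}
\end{lmm}
\begin{proof}
We drop the subscript $t$ where no confusion can arise. Let $v=v(\rho)$, and define
\[
g(y):=\rho y+\eta|y-v|=\max_\pm\bigl((\rho\pm\eta)y\mp\eta v\bigr),\qquad \Gamma:=\E\Phi_tg(0)-\Lambda(\rho).
\]
Lemma \ref{lem:comp}(iii) gives $\eta\,\xi(\rho)\le\Gamma$. Lemma \ref{lem:softmax}(i) gives
\[
\Gamma\le\E\max_\pm\bigl(f_{\rho\pm\eta}(0,t)\mp\eta v\bigr)-\Lambda(\rho)+2/\beta.
\]
The two numbers $\Lambda(\rho\pm\eta)\mp\eta v-\Lambda(\rho)$ are nonnegative and add up to $Q(\rho,\eta)$. Since $\eta\le\beta$, we conclude that
\begin{equation}\label{eq:Gamma}
\eta\,\xi(\rho)\le\Gamma\le\sqrt{V(\rho+\eta)}+\sqrt{V(\rho-\eta)}+Q(\rho,\eta)+2/\eta.
\end{equation}
By Theorem \ref{thm:incr}(ii), $\eta^{-1}\sqrt V\le\xi/16+C\eta^{-2}$ at every slope. So \eqref{eq:Gamma} and \eqref{eq:Qkappa} yield
\[
\xi(\rho)\le\tfrac18\max_\pm\xi(\rho\pm\eta)+C\eta^{-2}+\kappa(\rho,\eta).
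\]
Iterate this inequality with the step sizes $\eta/2,\eta/4,\ldots$ in place of $\eta$. All the slopes that appear lie in $[\rho-\eta,\rho+\eta]$, so each $\kappa$ term is at most $\kappa(\rho,\eta)$. Since $\xi\lesssim t$ at every slope, the remainder tends to zero, and we get
\[
\xi(\rho)\lesssim\sum_{k\ge0}8^{-k}\bigl(4^k\eta^{-2}+\kappa(\rho,\eta)\bigr).
\]
This proves \eqref{eq:local}.

By \eqref{eq:local}, Theorem \ref{thm:incr}(ii) and \eqref{eq:Qkappa},
\[
\sqrt{V(\rho\pm\eta)}\lesssim\eta^{-1}+\sqrt{\kappa(\rho,2\eta)}\lesssim\eta^{-1}+\eta\,\kappa(\rho,2\eta)\lesssim\eta^{-1}+Q(\rho,4\eta).
\]
Thus $\Gamma\lesssim\eta^{-1}+Q(\rho,4\eta)$, by \eqref{eq:Gamma}. Next, let
\[
Z:=\sup_y\bigl(|f_\rho(y,t)-f_\rho(v,t)-\rho(y-v)|-\eta|y-v|\bigr).
\]
Then $\E Z\lesssim\eta^{-1}$ by Theorem \ref{thm:incr}(i) and Lemma \ref{lem:max}, and
\[
f_\rho(\cdot,t)\le g+f_\rho(v,t)-\rho v+Z.
\]
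Apply to both sides the evolution from time $t$ to time $2t$, which has the law of $\Phi_t$, and take expectations. This gives $\Lambda_{2t}(\rho)\le2\Lambda_t(\rho)+\Gamma+\E Z$, which proves \eqref{eq:double}.
\end{proof}

\begin{thm}\label{thm:upper}
The limit \eqref{eq:rate} exists along the integers and is a finite convex function. If $\rho$ is regular, then \eqref{eq:mainup} holds for large $t$, with a constant that depends on $\rho$.
\end{thm}
\begin{proof}
Apply Lemma \ref{lem:comp}(iii) to the evolution from time $t$ to time $t+s$, with $g(y)=\rho y$ and $h=f_\rho(\cdot,t)$. The polymer in that lemma is independent of $h$, so $\Lambda_{t+s}\ge\Lambda_t+\Lambda_s$ for integers $s,t$. Hence $\oH=\lim\Lambda_t/t=\sup\Lambda_t/t$ exists, possibly as $+\infty$, and it is convex.

By \eqref{eq:double} with $\eta=t^{-1/2}$ and \eqref{eq:Qkappa}, we have $\Lambda_{2t}-2\Lambda_t\lesssim\sqrt t$ for large $t$. Therefore
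\begin{equation}\label{eq:G}
G_t:=t\oH(\rho)-\Lambda_t(\rho)=\sum_{k\ge0}2^{-k-1}\bigl(\Lambda_{2^{k+1}t}(\rho)-2\Lambda_{2^kt}(\rho)\bigr)\lesssim\sqrt t.
\end{equation}
In particular $\oH$ is finite, and $G_t\ge0$.

Now let $\rho$ be regular. Then there is a constant $A$ such that $\oH(\rho+\eta)+\oH(\rho-\eta)-2\oH(\rho)\le A\eta^2$ for all $\eta\in(0,1]$. Since $\Lambda_t\le t\oH$ at every slope,
\begin{equation}\label{eq:QG}
Q_t(\rho,\eta)\le At\eta^2+2G_t\qquad(0<\eta\le1).
\end{equation}
Take $\eta=t^{-1/3}$, which is at most $\beta$ for large $t$, and fix $\theta\in(0,1)$. As $Q_t(\rho,\cdot)$ is convex and vanishes at zero, for large $t$ we have
\[
Q_t(\rho,4\eta)\le\theta Q_t(\rho,4\eta/\theta)\le16A\theta^{-1}t^{1/3}+2\theta G_t.
\]
The left side of \eqref{eq:double} equals $2G_t-G_{2t}$. So if $\theta$ is a small enough constant, then
\[
2G_t-G_{2t}\le\tfrac14G_t+C(1+A)t^{1/3},\qquad\text{and hence}\qquad G_t\le\tfrac47G_{2t}+C(1+A)t^{1/3}.
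\]
Iterate the last inequality. Since $\frac47\sqrt2<1$, the remainder tends to zero by \eqref{eq:G}, and we obtain $G_t\lesssim(1+A)t^{1/3}$. Finally, by \eqref{eq:local}, \eqref{eq:Qkappa} and \eqref{eq:QG},
\[
\xi_t(\rho)\lesssim\eta^{-2}+\eta^{-1}Q_t(\rho,2\eta)\lesssim(1+A)t^{2/3}.
\]
Theorem \ref{thm:incr}(ii) gives the same bound for the variance.
\end{proof}

\section{The main argument for the lower bound}\label{sec:lower}
Theorem \ref{thm:incr}(iii) shows that a solution started from rough data stays rough. We now prove that $f_\rho$ has nearly the same increments as such a solution, up to distances of order $t^{2/3-o(1)}$. Fix any $\rho\in\R$, and set
\begin{equation}\label{eq:params}
r:=\Bigl(\frac2{\beta t}\Bigr)^{1/3},\qquad n:=\lceil(\log t)^2\rceil,\qquad \eta:=(2n+2)r,\qquad \epsilon_t:=\frac{\beta^{2/3}}{(\log t)^5}.
\end{equation}
Let $L=L(t)$ be as in Theorem \ref{thm:incr}(iii). For $\theta\in\R$, let $h_\theta$ be the solution at time $t$ started from $(\rho+\theta)y+\omega_L(y)$. Given $x>0$ and a function $h$, write $\Delta h:=h(x)-h(0)$.

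\begin{thm}\label{thm:sandwich}
For large $t$ and each $x\in(0,r^{-2}]$, with probability at least $1-C/\log t$,
\[
\Delta h_{-\eta}-t^{-1/4}\le\Delta f_\rho(\cdot,t)\le\Delta h_\eta+t^{-1/4}.
\]
\end{thm}

The proof needs two slopes slightly above $\rho$ whose polymers end far apart. Since $\rho$ may not be regular, we find them by the pigeonhole principle. Let $w_p(x')$ denote $\langle\gamma_0\rangle$ for the polymer of $f_p$ from $(x',t)$.

\begin{lmm}\label{lem:separate}
For large $t$, there are deterministic slopes $\rho+2r\le p_1<p_2\le\rho+2nr$, a point $y_*$ and a number $d\ge cr^{-2}\log t$ such that, for each $x'\in[0,r^{-2}]$,
\[
\P\bigl(w_{p_1}(x')\le y_*-d\ \text{ and }\ w_{p_2}(x')\ge y_*+d\bigr)\ge1-C/\log t.
\]
\end{lmm}
\begin{proof}
For $1\le j\le n$, let $\rho_j:=\rho+2jr$ and $\kappa_j:=\kappa_t(\rho_j,r)$. By Lemma \ref{lem:shear} and \eqref{eq:Qkappa},
\[
2b_*t\ge\kappa_j\ge\beta rt-\frac2{rt}\ge r^{-2}\ge1.
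\]
For large $t$ we have $r\le\beta$, so \eqref{eq:local} gives $\xi_t(\rho_j)\lesssim\kappa_j$.

The $n$ numbers $\kappa_j$ fall into at most $C\log t$ intervals of the form $[2^k,2^{k+1})$. One of these intervals therefore contains $\kappa_j$ for at least $c\log t$ indices. Let $i$ and $j$ be the first and last of these indices, and set $p_1:=\rho_i$ and $p_2:=\rho_j$. Then
\[
4d:=v_t(p_2)-v_t(p_1)\ge\sum_{i<l<j}\kappa_l\ge c\max\{\kappa_i,\kappa_j\}\log t.
\]
In particular $d\ge cr^{-2}\log t$, and $x'\le d/2$ for large $t$. Let $y_*$ be the midpoint of $v_t(p_1)$ and $v_t(p_2)$. By stationarity, $\E|w_p(x')-x'-v_t(p)|\le\xi_t(p)$. So for $p\in\{p_1,p_2\}$, Markov's inequality gives
\[
\P\bigl(|w_p(x')-v_t(p)|>d\bigr)\le2\xi_t(p)/d\lesssim1/\log t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sandwich}]
Reflecting space replaces $H(u)$ by $H(-u)$ and preserves our assumptions, the law of the noise, and the parameters $M$ and $\beta$. Together with the stationarity of increments, it turns the first inequality into the second. So we prove only the second.

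\smallskip
\emph{Step 1: Lipschitz initial data.} Let $\tilde\omega$ be the function with $\tilde\omega(0)=\omega_L(0)$ whose derivative is $\omega_L'$ truncated to $[-M/2,M/2]$. Let $\tilde h$ be the solution at time $t$ started from $(\rho+\eta)y+\tilde\omega(y)$. By \eqref{eq:fk} and \eqref{eq:speed}, for $x'\in\{0,x\}$,
\[
|h_\eta(x')-\tilde h(x')|\le\int\bigl(|\omega_L'(z)|-M/2\bigr)_+\bigl\langle1\{x'+b_*t+|B_t|\ge|z|\}\bigr\rangle dz.
\]
By \eqref{eq:M}, the right side has mean at most $Ct^{-3}$. It is therefore enough to show that
\begin{equation}\label{eq:goal}
\Delta f_\rho(\cdot,t)\le\Delta\tilde h+4t^{-1/2}
\end{equation}
with probability at least $1-C/\log t$.

The increment $\tilde\omega(y)-\tilde\omega(y')$ has mean zero by symmetry. Since $\|\varphi_L'\|_{L^1}\le2\|\varphi\|_{L^1}$, the Cauchy--Schwarz and Young inequalities show that it is a Lipschitz function of $W_0$, with constant $2\|\varphi\|_{L^1}|y-y'|^{1/2}$. By Gaussian concentration, its fourth moment is at most $C|y-y'|^2$. Take $p_1,p_2,y_*,d$ from Lemma \ref{lem:separate}. Then Lemma \ref{lem:max} shows that
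\[
Z:=\sup_y\bigl(|\tilde\omega(y)-\tilde\omega(y_*)|-r|y-y_*|\bigr)\quad\text{satisfies}\quad\E Z\lesssim r^{-1}.
\]

\smallskip
\emph{Step 2: The good event.} Let $\Omega$ be the event that $Z\le rd/8$ and that, for both $x'\in\{0,x\}$,
\[
w_{p_1}(x')\le y_*-d,\qquad w_{p_2}(x')\ge y_*+d,\qquad \me(x')\le t^{-1/2}.
\]
By Lemma \ref{lem:separate}, Markov's inequality and $r^2d\ge c\log t$, we have $\P(\Omega)\ge1-C/\log t$. We work on $\Omega$ from now on. Note that $rd\ge4t^{1/4}$ for large $t$.

Let $\ell_p(y):=p(y-y_*)$ and $F_p:=\Phi_t\ell_p=f_p(\cdot,t)-py_*$. Lemma \ref{lem:comp}(iii) gives $F_{p'}\ge F_p+(p'-p)(w_p-y_*)$. Hence, at the points $0$ and $x$,
\begin{equation}\label{eq:gaps}
F_\rho\ge F_{p_1}+rd,\qquad F_{p_2+r}\ge F_{p_2}+rd.
\end{equation}

\smallskip
\emph{Step 3: Cutting the initial data at $y_*$.} Let $g(y):=\ell_{\rho+\eta}(y)+\tilde\omega(y)-\tilde\omega(y_*)$. Then $g$ is $M$-Lipschitz for large $t$, and $\Phi_tg$ differs from $\tilde h$ by a constant. Since $\rho+\eta-r\ge p_2+r$, the definition of $Z$ gives
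\begin{equation}\label{eq:cones}
g\ge\ell_{p_2+r}-Z\ \text{ on }[y_*,\infty),\qquad g\le\ell_{p_2}+Z\ \text{ on }(-\infty,y_*].
\end{equation}
Define two more $M$-Lipschitz functions,
\[
g^{\mathrm L}:=\begin{cases}\ell_\rho&\text{on }(-\infty,y_*],\\ \ell_{-M}&\text{on }[y_*,\infty),\end{cases}\qquad
g^{\mathrm R}:=\begin{cases}\ell_M&\text{on }(-\infty,y_*],\\ g&\text{on }[y_*,\infty).\end{cases}
\]
We now apply Lemma \ref{lem:softmax}(ii) three times. All inequalities between solutions below are asserted at the points $0$ and $x$.

First, $g^{\mathrm L}\le\ell_\rho\le\max\{g^{\mathrm L},\ell_{p_1}\}$. By the first inequality in \eqref{eq:gaps},
\begin{equation}\label{eq:left}
\Phi_tg^{\mathrm L}\le F_\rho\le\Phi_tg^{\mathrm L}+2t^{-1/2}.
\end{equation}
Second, $\ell_{p_2+r}\le\max\{g+Z,\ell_{p_2}\}$ by \eqref{eq:cones}. The second inequality in \eqref{eq:gaps} then gives $F_{p_2+r}\le\Phi_tg+Z+2t^{-1/2}$. Consequently,
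\[
\Phi_tg\ge F_{p_2}+rd-Z-1\ge(F_{p_2}+Z)+t^{1/4}.
\]
Third, $g^{\mathrm R}\le g\le\max\{g^{\mathrm R},\ell_{p_2}+Z\}$ by \eqref{eq:cones}. The last display then gives
\begin{equation}\label{eq:right}
\Phi_tg^{\mathrm R}\le\Phi_tg\le\Phi_tg^{\mathrm R}+2t^{-1/2}.
\end{equation}

Finally, $g^{\mathrm R}-g^{\mathrm L}$ is nondecreasing, so $\Delta\Phi_tg^{\mathrm L}\le\Delta\Phi_tg^{\mathrm R}$ by Lemma \ref{lem:comp}(ii). Combining this with \eqref{eq:left} and \eqref{eq:right}, we get $\Delta F_\rho\le\Delta\Phi_tg+4t^{-1/2}$. This is \eqref{eq:goal}.
\end{proof}

\section{Completing the proof of Theorem \ref{thm:main}}\label{sec:final}
Theorem \ref{thm:upper} gives \eqref{eq:mainup}, and Theorem \ref{thm:incr}(i) gives the upper bound in \eqref{eq:mainrough}. It remains to prove the lower bounds.

Take $\epsilon_t$ as in \eqref{eq:params}, so that $\epsilon_t=t^{-o(1)}$, and let $r_0\le x\le\epsilon_tt^{2/3}$. For large $t$ we have $x\le r^{-2}\le t$ and $\eta^2x\lesssim1/\log t$. By Lemma \ref{lem:comp}(ii), $\Delta h_{-\eta}\le\Delta h_0\le\Delta h_\eta$, and by stationarity, $\E\Delta h_\theta=(\rho+\theta)x$. On the event in Theorem \ref{thm:sandwich},
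\[
|\Delta f_\rho(\cdot,t)-\Delta h_0|\le(\Delta h_\eta-\Delta h_{-\eta})+t^{-1/4}.
\]
The term in parentheses is nonnegative and has mean $2\eta x\lesssim\sqrt{x/\log t}$. Therefore
\[
x^{-1/2}\bigl(\Delta f_\rho(\cdot,t)-\Delta h_0\bigr)\to0
\]
in probability as $t\to\infty$, uniformly over the stated range of $x$.

By Theorem \ref{thm:incr}(i) and (iii), the variable $x^{-1/2}(\Delta h_0-\rho x)$ has second moment at least $c$ and fourth moment at most $C$. By the Paley--Zygmund inequality, its absolute value exceeds $c$ with probability at least $c$. It follows that for large $t$,
\[
\P\bigl(|f_\rho(x,t)-f_\rho(0,t)-\rho x|\ge c\sqrt x\bigr)\ge c.
\]
This proves the lower bound in \eqref{eq:mainrough}. The variance of the increment is at most $4V_t(\rho)$, so the choice $x=\epsilon_tt^{2/3}$ gives $V_t(\rho)\ge c\,\epsilon_tt^{2/3}$. The lower bound on $\xi_t(\rho)$ now follows from Theorem \ref{thm:incr}(ii). This proves \eqref{eq:mainlow}, and with it Theorem \ref{thm:main}. \qed

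\smallskip
To prove Remark \ref{rem:avg}, note that $\int_I\kappa_t(\rho,\eta)d\rho\le4b_*\eta t$ for every $\eta>0$, because $v_t$ is monotone and bounded by $b_*t$. Now integrate \eqref{eq:local} over $I$ with $\eta=t^{-1/3}$, and apply Theorem \ref{thm:incr}(ii).

\end{document}
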